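\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\let\epsilon\varepsilon
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Leb{\operatorname{Leb}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{A criterion for smooth realization with singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an ergodic automorphism of finite entropy, we ask how close to smooth a finite-dimensional volume-preserving model of it can be made. A model always exists if arbitrary singularities are allowed, and it was shown recently that a model without singularities need not exist. We locate the boundary between these two facts. Measure the singularity of a model at a point by the logarithm $g$ of the local H\"older constant of its derivative. We prove that every ergodic automorphism of finite entropy has a model with $\Phi(g)$ integrable if and only if $\int_1^\infty\Phi(t)t^{-2}\,dt<\infty$. When the integral converges, the model can be a countable interval exchange. When it diverges, a generic automorphism is not even a factor of such a model, in any dimension. The models need not be invertible, or continuous on any open set. In particular, realization fails for Sobolev maps, and for DiPerna--Lions flows, of any order of differentiability greater than one.
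\end{abstract}
\centerline{\em Keywords: Smooth realization, singularities, Sobolev maps, common information.}

\section{Introduction}
Given an ergodic measure-preserving transformation $T$ of finite entropy, one would like to represent it by a differentiable map $f$ of a finite-dimensional space that preserves a volume. This is the smooth realization problem, which goes back to von Neumann (see \cite[Problem 7.7]{fk}). The answer is positive if $f$ may have arbitrary singularities, and negative if it may have none. Billiard maps, continued fraction maps, maps of open domains and flows of non-Lipschitz vector fields all lie between these extremes. Here we determine how strong the singularities must be allowed to be for every $T$ to have a model.

We measure singularities as follows. A model has a derivative $A$ with $\log^+\|A\|$ integrable, which is the usual condition for Lyapunov exponents to exist. Its {\em singularity function} is a function $g$ such that the H\"older estimates of a $C^{1+\alpha}$ map hold between any two points $x,y$, with constant $e^{g(x)+g(y)}$. For a $C^{1+\alpha}$ map $g$ is bounded. For a piecewise smooth map it is comparable to the logarithm of the inverse distance to the singular set. For a Sobolev map it may be unbounded on every open set. The question is which moments $\int\Phi(g)$ can always be made finite.

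\noindent{\bf Prior work.}
Finite entropy is necessary for a smooth model on a compact manifold \cite{ku}, and it is sufficient for a model by an area-preserving homeomorphism of the torus \cite{lt}. For actions of $\mathbb Z^2$ further obstructions were found in \cite{kt}. Arnoux, Ornstein and Weiss \cite{aow} showed that every aperiodic transformation is a countable interval exchange, and deduced that every ergodic flow has a $C^\infty$ model on an open surface. Their theorem puts no bound on the singularities. The ergodic theory of maps with mild singularities was developed in \cite{ks}.

The closest work is \cite{oai}. It constructs an ergodic transformation of zero entropy that is not isomorphic to any $C^\infty$ diffeomorphism of a compact manifold preserving a smooth positive density. The proof uses uniform bounds on the derivatives of the map and of its inverse. To our knowledge, the range between \cite{aow} and \cite{oai} has not been determined.

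\noindent{\bf The results.}
Our main result is the following; the definitions are in the next section.

\noindent{\bf Theorem.} Let $\Phi$ be non-decreasing. Every ergodic automorphism of finite entropy has a model with $\Phi(g)$ integrable if and only if $\int_1^\infty\Phi(t)t^{-2}\,dt<\infty$.

Thus $g$ can always be placed in $L^q$ for all $q<1$, but in general not in $L^1$. In terms of tails, the measure of $\{g>t\}$ can always be made $O(1/t)$, and no prescribed improvement of this rate holds for a generic automorphism, even one that is only required to be a factor of the model. As applications, we rule out maps and incompressible flows whose derivative has any positive fractional smoothness in $L^1$.

The positive half is the construction of \cite{aow}, carried out with towers of doubling heights. The negative half shares its plan with \cite{oai}: smooth orbits have an approximate product structure whose cost is summable over time scales, and this is set against words that are tied by bilinear constraints. We do not use the results of that paper, and we carry out both steps differently. The product structure is obtained from a Gram determinant, as a bound on common information in the sense of \cite{wy}. It is applied to Whitney extensions of iterates of the model, so it needs neither inverses nor regularity near the orbit. The contradiction comes from a recursion for conditional entropies, with the constraints spread over the scales in proportion to the increments of $\Phi$. This is what gives the exact threshold. That bilinear relations produce mutual information that cannot be extracted is known from \cite{cm}, and the character estimate we use for it is the one behind \cite{cg}.

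The criterion concerns all automorphisms at once; it does not describe which individual ones have a model. It also says nothing about maps that are merely $C^1$ or Lipschitz.

\section{Preliminaries}\label{s:prel}
An {\em automorphism} is an invertible transformation of $[0,1)$ preserving Lebesgue measure $\lambda$. Automorphisms form a Polish space under the weak topology, in which $T_i\to T$ means $\lambda(T_iB\,\triangle\,TB)\to0$ for all measurable $B$. A property is {\em generic} if it holds on a dense $G_\delta$ set. A generic automorphism is weakly mixing \cite{hal} and has zero entropy \cite{ro}. Cyclic permutations of the dyadic intervals of a given rank, taken over all large ranks, are dense \cite{hal}. An ergodic automorphism of finite entropy has a finite generating partition \cite{kr}.

\begin{definition}[model]\label{d:model}
A model consists of a Borel set $\Omega\subset[0,1]^d$ and a Borel map $f:\Omega\to\Omega$ preserving a probability measure $\mu$ with a density $\rho\in L^p$, $p>1$, together with a number $\alpha\in(0,1]$ and Borel functions $A:\Omega\to\R^{d\times d}$ and $g:\Omega\to[0,\infty)$, such that $b:=\log^+\|A\|$ is $\mu$-integrable and, for all $x,y\in\Omega$,
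\begin{equation}\label{eq:jet}
\begin{aligned}
|f(y)-f(x)-A(x)(y-x)|&\le e^{g(x)+g(y)}|y-x|^{1+\alpha},\\
\|A(y)-A(x)\|&\le e^{g(x)+g(y)}|y-x|^{\alpha}.
\end{aligned}
\end{equation}
\end{definition}

Pointwise inequalities of this kind are familiar from \cite{haj,cdl}. It is enough to have them on a set of full measure, since we can pass to a forward invariant subset. The parameters $d,p,\alpha$ may depend on the model. We write $A_\ell(x):=A(f^{\ell-1}x)\cdots A(x)$.

\begin{definition}[class of a model]
Let $\Phi:[0,\infty)\to[0,\infty)$ be non-decreasing. A model is of class $\Phi$ if $\int\Phi(g)\,d\mu<\infty$.
\end{definition}

An automorphism $T$ is a {\em factor} of a model if there is a measurable $\pi:\Omega\to[0,1)$ with $\pi_*\mu=\lambda$ and $\pi\circ f=T\circ\pi$ a.e.

We use {\bf Whitney's extension theorem} in the following form \cite[Ch.~VI, Theorem 4]{st}. Suppose that $F$ and $A$ are defined on a subset of $\R^d$, are bounded by $M$, and satisfy the inequalities (\ref{eq:jet}) with $M$ in place of $e^{g(x)+g(y)}$. Then $F$ extends to a $C^1$ map of $\R^d$ whose derivative extends $A$ and is $\alpha$-H\"older with constant at most $C(d,\alpha)M$.

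Entropy $H$ and mutual information $I$ are measured in bits. An event behind the conditioning bar means that they are computed under the conditional law. For finite-valued $s,s',Y,Y'$ we have
\begin{equation}\label{eq:info}
H(s,s'|Y,Y')\le H(s|Y)+H(s'|Y')-I(s;s')+I(Y;Y'),
\end{equation}
since equality holds with $I(s,Y;s',Y')$ in place of $I(s;s')$.

For a $d\times d$ matrix $M$ put $a(M):=\log\det(\mathrm{Id}+M^TM)$. The determinant is the sum of the squared Hilbert--Schmidt norms of the exterior powers of $M$. Therefore
\begin{equation}\label{eq:a}
a(MM')\le a(M)+a(M'),\qquad 0\le a(M)\le d\,(1+2\log^+\|M\|).
\end{equation}
For a surjective matrix $J$ put $\Delta(J):=(\det JJ^T)^{1/2}$ and $J^+:=J^T(JJ^T)^{-1}$, so that $J^+\eta$ is the shortest solution of $J\xi=\eta$. By {\em cubes of side $r$} we mean the half-open cubes of the grid $r\mathbb Z^d$.

\section{Main results}\label{s:main}
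The obstruction is built from the following graphs. Let $S$ be a set of size $2^h$, and let $0\le\gamma\le h/8$ be an integer. Identify $S$ with $\F_{2^{h-\gamma}}\times\F_2^\gamma$, fix a linear surjection $\vartheta:\F_{2^{h-\gamma}}\to\F_2^\gamma$, and define
$$
E(S,\gamma):=\{((y,z),(y',z'))\in S\times S:\ z+z'=\vartheta(yy')\}.
$$
This set has $2^{2h-\gamma}$ elements, and both marginals of the uniform distribution on it are uniform.

Suppose that $\int_1^\infty\Phi(t)t^{-2}\,dt=\infty$. For an integer $n\ge2$ and $j\ge0$ put
$$
m:=n^3,\quad L_j:=(2m)^jn^4,\quad t_j:=\frac{L_j}{n^2},\quad
\kappa_j:=\min\Big\{1,\frac{\Phi(t_{j+1})-\Phi(t_j)}{L_{j+1}}\Big\}.
$$
Since $\int_{t_{j-1}}^{t_j}\Phi(t)t^{-2}dt\le2m\Phi(t_j)/t_j$, the series $\sum\Phi(t_j)/t_j$ diverges. Summation by parts then gives $\sum\kappa_j=\infty$. Let $k$ be the least integer with $\kappa:=\kappa_0+\dots+\kappa_{k-1}\ge n^3$. For $j<k$ define
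$$
\gamma_j:=\Big\lfloor\frac{L_{j+1}}{32n}\cdot\frac{\kappa_j}{\kappa}\Big\rfloor,\qquad
S_0:=\{0,1\}^{n^3},\qquad S_{j+1}:=E(S_j^m,\gamma_j)\subset S_j^{2m}.
$$
Write $|S_j|=2^{h_j}$. Then $h_0/L_0=1/n$ and $h_{j+1}/L_{j+1}=h_j/L_j-\gamma_j/L_{j+1}$. By induction $h_j/L_j\ge1/(2n)$, so that
\begin{equation}\label{eq:h}
mh_j\ge\frac{L_{j+1}}{4n}\ge8\gamma_j,
\end{equation}
and the definition is legitimate. An element of $S_j$ is a string of $L_j/n$ bits. Given two binary words $u_0,u_1$ of length $n$, it {\em spells} the word of length $L_j$ obtained by replacing each bit $i$ with $u_i$.

Let $P:[0,1)\to\{0,1\}$ be the indicator of $[1/2,1)$. Say that an automorphism $T$ {\em has an $n$-tower} if there are words $u_0,u_1\in\{0,1\}^n$ that differ in at least $n/2$ places, a set $B$, and a measurable $s:B\to S_k$, such that
\begin{itemize}
\item[(a)] the sets $T^iB$, $0\le i<L_k$, are disjoint, and $L_k\lambda(B)>1/2$;
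\item[(b)] $s$ is uniformly distributed on $B$;
\item[(c)] the word $(P(T^ix))_{0\le i<L_k}$ differs from the word spelled by $s(x)$ in a fraction of places whose mean over $x\in B$ is less than $1/n$.
\end{itemize}

The following theorem is proved in Section~\ref{s:proofs}.

\begin{theorem}\label{th:main}
For a non-decreasing $\Phi:[0,\infty)\to[0,\infty)$ the following are equivalent:
\begin{itemize}
\item[(i)] $\int_1^\infty\Phi(t)t^{-2}\,dt<\infty$.
\item[(ii)] Every ergodic automorphism of finite entropy is isomorphic to a model of class $\Phi$.
\item[(iii)] The automorphisms that are factors of models of class $\Phi$ form a non-meagre set.
\end{itemize}
If (i) fails, then the automorphisms that have an $n$-tower for infinitely many $n$ form a dense $G_\delta$ set, and none of them is a factor of a model of class $\Phi$.
\end{theorem}

When (i) fails there are thus weakly mixing counterexamples of zero entropy. Their products with Bernoulli shifts are counterexamples of every positive entropy.

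\section{Examples}\label{s:ex}
All the models in this section have $g\in L^1(\mu)$. By Theorem~\ref{th:main} with $\Phi(t)=t$, there is one generic set of automorphisms none of which is a factor of any of them.

The first example is a map that is smooth off a singular set. Suppose that $f$ is $C^1$ on a ball of radius $r(x)\le1$ around each $x\in\Omega$, and that $A=Df$ is $\alpha$-H\"older on this ball with constant $1/r(x)$. Then (\ref{eq:jet}) holds with
\begin{equation}\label{eq:r}
g=\log(2\sqrt d)+b+2\log(1/r).
\end{equation}
For $|y-x|<r(x)$ this is Taylor's formula. For the other pairs the left-hand sides are at most $2\sqrt d\,e^{b(x)}$ and $2e^{b(x)+b(y)}$. So $g$ is integrable when $b$ and $\log r$ are. This is the case if the first two derivatives of $f$ grow polynomially near a singular set whose neighbourhoods have polynomially small measure, as in \cite{ks}. It also covers $C^{1+\alpha}$ maps of compact manifolds with an invariant density in $L^p$. Cut the manifold along a triangulation, place the pieces in $[0,1]^d$, and take for $r(x)$ a small multiple of the distance from $\{x,fx\}$ to the cuts.

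The second example has no open set of smoothness. Let $u\in W^{1,1}(\R^d;\R^d)$, and suppose that for some $\sigma\in(0,1]$
\begin{equation}\label{eq:nik}
\|Du(\cdot+z)-Du\|_{L^1}\le c|z|^\sigma\quad\text{for all }z.
\end{equation}
This holds for compactly supported maps in $W^{1+\sigma,q}$, $q\ge1$, and when $Du$ has bounded variation. Put $R(x,z):=u(z)-u(x)-Du(x)(z-x)$. By (\ref{eq:nik}), $\int|R(x,x+z)|\,dx\le c|z|^{1+\sigma}$. Fix $\alpha<\sigma$ and define
$$
\eta(x):=\sum_{i:\ 2^{-i}\le4\sqrt d}2^{i(\alpha+d)}\int_{|z-x|<2^{-i}}\big(\|Du(z)-Du(x)\|+2^i|R(x,z)|\big)\,dz .
$$
Then $\|\eta\|_{L^1}\le Cc$. We have
$$
R(x,y)=R(x,z)-R(y,z)+(Du(x)-Du(y))(z-y).
$$
Average this identity, and the triangle inequality for $Du$, over $|z-x|<|y-x|$. For $x,y\in[0,1]^d$ we get
\begin{equation}\label{eq:haj}
\frac{\|Du(y)-Du(x)\|}{|y-x|^\alpha}+\frac{|R(x,y)|}{|y-x|^{1+\alpha}}\le C(\eta(x)+\eta(y)).
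\end{equation}
Hence, if $u$ preserves a probability measure on $[0,1]^d$ with density in $L^p$, it is a model with $A=Du$ and $g=C+\log(1+\eta)$. Both $b$ and $g$ are $\mu$-integrable by H\"older's inequality.

The third example is an incompressible flow. Let $v_\theta$, $0\le\theta\le1$, be divergence-free vector fields supported in $[0,1]^d$. Suppose that $v\in L^1([0,1];W^{1,1})$ and that $v_\theta$ satisfies (\ref{eq:nik}) with a constant $c_\theta$ integrable in $\theta$. The flow $X_\theta$ of DiPerna and Lions \cite{dl} preserves Lebesgue measure, so
$$
G(x):=\int_0^1(\|Dv_\theta\|+\eta_\theta)(X_\theta(x))\,d\theta
$$
is integrable. Let $f=X_1$, and let $A(x)$ be the time-one solution of $M'=Dv_\theta(X_\theta(x))M$, $M(0)=\mathrm{Id}$. By (\ref{eq:haj}) and Gr\"onwall's inequality,
$$
|X_\theta(y)-X_\theta(x)|\le e^{C(G(x)+G(y))}|y-x|.
$$
Variation of constants and (\ref{eq:haj}) now give (\ref{eq:jet}) with $g=C(1+G)$, and $b\le G$. So the period map of such a time-periodic flow is a model with integrable $g$.

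\section{Tail estimates}
One can also ask for a bound on the distribution of $g$ instead of a moment. Here the threshold is weak $L^1$.

A {\bf countable interval exchange} is an automorphism that is a translation on each of countably many disjoint open intervals of total length $1$. Let $r(x)$ be the distance from $x$ to the ends of its interval. By (\ref{eq:r}), such a map is a model with $A=1$ and $g=\log2+2\log(1/r)$.

\begin{theorem}[tails]\label{th:tail}
Every ergodic automorphism of finite entropy is isomorphic to a countable interval exchange with $\lambda(g>t)=O(1/t)$. Conversely, let $\epsilon:(0,\infty)\to(0,\infty)$ satisfy $\liminf_{t\to\infty}\epsilon(t)=0$. Then a generic automorphism is not a factor of any model with $\mu(g>t)=O(\epsilon(t)/t)$.
\end{theorem}

\section{Proofs}\label{s:proofs}
We begin with six lemmas. In the first three, constants denoted by $C$, and those implied by $\asymp$, depend only on $d$ and $\alpha$.

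\begin{lemma}[smooth extension of an iterate]\label{l:ext}
Consider a model, and let $t\ge1$ and $1\le\ell\le e^t$. Let $\Omega'$ be the set of $x$ with $\max_{i<\ell}g(f^ix)\le t$ and $\sum_{i<\ell}b(f^ix)\le t$. There is a $C^1$ map $F:\R^d\to\R^d$ with $F=f^\ell$ and $DF=A_\ell$ on $\Omega'$, whose derivative is $\alpha$-H\"older with constant $e^{Ct}$. Moreover, if $x,y\in\Omega'$ and $|y-x|\le e^{-Ct}$, then $|f^iy-f^ix|\le2e^t|y-x|$ for $0\le i\le\ell$.
\end{lemma}

The map $F$ need not preserve any measure. It serves only to estimate volumes.

\begin{proof}
Let $x,y\in\Omega'$ and $\xi_i:=f^iy-f^ix$. Then $|\xi_{i+1}-A(f^ix)\xi_i|\le e^{2t}|\xi_i|^{1+\alpha}$. Every product of consecutive matrices along either orbit has norm at most $e^t$. If $|\xi_{i'}|\le2e^t|\xi_0|$ for all $i'<i$, it follows that
$$
|\xi_i-A_i(x)\xi_0|\le\ell e^{3t}(2e^t|\xi_0|)^{1+\alpha}\le4e^{6t}|\xi_0|^{1+\alpha}.
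$$
When $4e^{6t}|\xi_0|^\alpha\le1$ this gives $|\xi_i|\le2e^t|\xi_0|$, so both estimates hold for all $i\le\ell$ by induction. Telescoping the product then gives $\|A_\ell(y)-A_\ell(x)\|\le2e^{6t}|\xi_0|^\alpha$. When $4e^{6t}|\xi_0|^\alpha>1$, the two H\"older estimates hold with constant $e^{Ct}$ because $|f^\ell|\le\sqrt d$ and $\|A_\ell\|\le e^t$. Now apply Whitney's theorem.
\end{proof}

For the next two lemmas, let $m\ge2$, and let $F:\R^d\to\R^d$ be a $C^1$ map whose derivative is $\alpha$-H\"older with constant $\Lambda$. The {\em defect} of a point is
$$
D(x):=\sum_{i=0}^{2m-1}a(DF(F^ix))-a(DF^{2m}(x))\ge0 .
$$
We record an orbit as a pair of halves,
$$
o(x):=\big((x,\dots,F^mx),(F^mx,\dots,F^{2m}x)\big).
$$
These are exactly the zeros $y=(y^-,y^+)\in(\R^d)^{m+1}\times(\R^d)^{m+1}$ of
$$
\Psi(y):=\big((y^-_{i+1}-F(y^-_i))_{i<m},\ (y^+_{i+1}-F(y^+_i))_{i<m},\ y^+_0-y^-_m\big).
$$
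The matrix $J(y):=D\Psi(y)$ is surjective, its kernel has dimension $d$, and $\|J(y)-J(y')\|\le\Lambda|y-y'|^\alpha$.

\begin{lemma}[volume of tubes]\label{l:tube}
For every $x$ we have $\|J(o(x))^+\|^2\le2^de^{D(x)+1}$. Further, let $y$ and $R>0$ satisfy
\begin{equation}\label{eq:small}
|J(y)^+\Psi(y)|\le R,\qquad\|J(y)^+\|\,\Lambda(3R)^\alpha\le\frac1{10d(m+1)}.
\end{equation}
Then $\Leb\{x:|o(x)-y|<3R\}\asymp R^d/\Delta(J(y))$.
\end{lemma}

In words, a small defect makes the linearized orbit equation well conditioned. The volume of the orbits near a pseudo-orbit is then given by one determinant.

\begin{proof}
After reordering its rows, $J=J(o(x))$ is the map $\xi\mapsto(\xi_{i+1}-M_i\xi_i)_{0\le i\le2m}$. Here the $M_i$ are the $2m$ matrices $DF(F^ix)$ with an identity matrix inserted in the middle. Write $J=[J_0\,|\,J_1]$, where $J_0$ consists of the first $d$ columns. Then $\det J_1=1$, and $Do(x)$ is the map $\xi_0\mapsto(\xi_0,-J_1^{-1}J_0\xi_0)$. Hence
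\begin{equation}\label{eq:gram}
\det JJ^T=\det\big(\mathrm{Id}+(J_1^{-1}J_0)^TJ_1^{-1}J_0\big)=\det\big(Do(x)^TDo(x)\big)\ge e^{a(DF^{2m}(x))}.
\end{equation}
Let $Q$ be the block diagonal part of $JJ^T$, with blocks $\mathrm{Id}+M_iM_i^T$. The matrix $Q^{-1/2}JJ^TQ^{-1/2}$ has unit diagonal, and by (\ref{eq:gram}) its determinant is at least $2^{-d}e^{-D(x)}$. By the inequality of arithmetic and geometric means, the product of all its eigenvalues but the smallest is at most $e$. So the smallest is at least $2^{-d}e^{-D(x)-1}$. Since $Q\ge\mathrm{Id}$, the first claim follows.

For the second claim write $J=J(y)$, let $\Pi$ be the orthogonal projection onto $\ker J$, and put $\Theta(\xi):=\Pi\xi+J^+\Psi(y+\xi)$ for $|\xi|<3R$. Then
$$
D\Theta(\xi)-\mathrm{Id}=J^+(J(y+\xi)-J)
$$
has norm at most $\epsilon:=1/(10d(m+1))$, and $|\Theta(0)|\le R$. Thus $\Theta$ is $2$-bi-Lipschitz, and its image lies between the balls of radii $R$ and $5R$ about $0$. The point $y+\xi$ is an orbit exactly when $\Theta(\xi)\in\ker J$. So the orbits within $3R$ of $y$ form a set of $d$-dimensional Hausdorff measure $\asymp R^d$.

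On this set each of the $d(2m+1)$ singular values of $J(\cdot)$ is within a factor $1\pm\epsilon$ of its value at $y$. Hence $\Delta(J(\cdot))$ is within a factor $2$ of $\Delta(J(y))$. By (\ref{eq:gram}), $\Delta(J(o(x)))$ is the Jacobian of the embedding $o$, and the area formula finishes the proof.
\end{proof}

\begin{lemma}[common information of two half-orbits]\label{l:common}
Let $\Lambda\ge\max(m,C)$ and $r\le\Lambda^{-C}$. Let $x$ be a random point with density at most $\rho_0$, taking values in a set on which $D(x)\le\log\Lambda$ and $F^ix\in[0,1]^d$ for $0\le i\le2m$. Let $Z^-$ and $Z^+$ be the sequences of cubes of side $r$ visited by the two halves of $o(x)$. Then there is a function $W$ of $(Z^-,Z^+)$, with at most $r^{-d-1}$ values, such that
$$
I(Z^-;Z^+|W)\le\log_2\rho_0+Cm\log m .
$$
\end{lemma}

Thus the past and the future become almost independent after revealing about as much information as it takes to locate one point with precision $r$.

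\begin{proof}
Let $J_\pm$ be the derivatives of the two half-orbit equations, and let $\Pi_\pm$ be the orthogonal projections onto their kernels. Let $U_-$ be the diagonal block of $\Pi_-$ at coordinate $m$, and $U_+$ the diagonal block of $\Pi_+$ at coordinate $0$. Then $0\le U_\pm\le\mathrm{Id}$, and $J_\pm,U_\pm$ depend only on $y^\pm$. The matrix $U:=U_-+U_+$ is the Gram matrix of the last $d$ rows of $J$ projected onto $\ker J_-\oplus\ker J_+$. Writing $|\xi|_U:=|U^{-1/2}\xi|$, we therefore have
\begin{equation}\label{eq:schur}
\Delta(J)=\Delta(J_-)\Delta(J_+)(\det U)^{1/2},\qquad|J^+(0,0,\xi)|=|\xi|_U .
\end{equation}
Solving the half-orbit equations first and correcting the last equation afterwards gives
\begin{equation}\label{eq:inv}
\|J^+\|\le K+(1+2K)\|U^{-1/2}\|,\qquad K:=\max\{\|J_-^+\|,\|J_+^+\|\}.
\end{equation}

For each value $z^-$ of $Z^-$ fix a value of $x$ that produces it, and let $y^-(z^-)$ be the first half of its orbit. Define $y^+(z^+)$ likewise. By Lemma~\ref{l:tube}, $\|J(o(x))^+\|\le\Lambda$ for every value of $x$. Deleting rows does not decrease the least singular value, so $K\le\Lambda$ for all these halves. For any pair $z=(z^-,z^+)$ put $y(z):=(y^-(z^-),y^+(z^+))$. Then $\Psi(y(z))=(0,0,\xi(z))$, where $\xi(z):=y^+_0(z^+)-y^-_m(z^-)$.

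Let $R:=r\sqrt{d(2m+2)}$. If $z$ is produced by a value $x$, then $|y(z)-o(x)|\le R$. Since $r\le\Lambda^{-C}$, this gives $\|J(y(z))^+\|\le2\Lambda$. Also $\Psi(y(z))$ differs from $J(y(z))(y(z)-o(x))$ by at most $\Lambda R^{1+\alpha}$. By (\ref{eq:schur}),
\begin{equation}\label{eq:actual}
U(z)\ge(2\Lambda)^{-2}\,\mathrm{Id},\qquad|\xi(z)|_{U(z)}\le2R .
\end{equation}

Round the entries of $U_\pm$ to the nearest multiples of $1/(100d\Lambda^2)$. Call the results $\hat U_\pm$, and put $\hat U:=\hat U_-+\hat U_+$. By (\ref{eq:actual}), $\hat U\ge\Lambda^{-2}\mathrm{Id}/5$. Let $W$ consist of $\hat U_-$, $\hat U_+$ and the cube of side $R$ that contains $\hat U^{-1/2}y^+_0(Z^+)$. It takes at most $(C\Lambda)^{4d^2+d}r^{-d}\le r^{-d-1}$ values.

For a value $w$, let $\mathcal Z_w^\pm$ be the set of values of $Z^\pm$ on $\{W=w\}$. The rectangles $\mathcal Z_w^-\times\mathcal Z_w^+$ are disjoint, because $\hat U_-$ is a function of $z^-$, while $\hat U_+$ and $y_0^+$ are functions of $z^+$. Take any $z$ in the rectangle of $w$. The rounding gives $0.9\,\hat U\le U(z)\le1.1\,\hat U$. There is a $\tilde z^+$ such that $(z^-,\tilde z^+)$ occurs on $\{W=w\}$. Applying (\ref{eq:actual}) to that pair, and using the last component of $w$, we get $|\xi(z)|_{\hat U}\le3R+\sqrt d\,R$. Hence
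$$
|J(y(z))^+\Psi(y(z))|\le8dR,\qquad\|J(y(z))^+\|\le10\Lambda^2,
$$
the second bound coming from (\ref{eq:inv}). So (\ref{eq:small}) holds with $8dR$ in place of $R$. By Lemma~\ref{l:tube} and (\ref{eq:schur}), the tube $\mathcal T(z):=\{x'\in\R^d:|o(x')-y(z)|<24dR\}$ satisfies
$$
\Leb\mathcal T(z)\asymp q(z):=\frac{R^d}{\Delta(J_-(z^-))\,\Delta(J_+(z^+))\,(\det\hat U)^{1/2}} .
$$

The function $q$ is a product on each rectangle, and $\P((Z^-,Z^+)=z)\le C\rho_0q(z)$. All tubes lie in $[-1,2]^d$. A point lies in at most $(Cm)^{d(m+1)}$ of them, since it determines each of the $2m+2$ cubes of $z$ up to $(Cm)^{d/2}$ choices. Thus the sum of $q$ over all rectangles is at most $C(Cm)^{d(m+1)}$.

Normalize $q$ to a probability distribution. The Kullback--Leibler divergence of the law of $(Z^-,Z^+)$ from it is at most $\log_2\rho_0+Cm\log m$. By the chain rule, this divergence is at least the mean over $w$ of the divergence of the conditional law from a product distribution. That mean is at least $I(Z^-;Z^+|W)$.
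\end{proof}

\begin{lemma}[the graphs have no small common information]\label{l:graph}
Let $|S|=N=2^h$ with $h\ge24$, and let $(s^-,s^+)$ be uniform on $E(S,\gamma)$. Let $G$ be an event with $\P(G)\ge1/2$, and let $W$ be a random variable that takes at most $N^{1/8}$ values on $G$. Then $I(s^-;s^+|W,G)\ge\gamma/2-2$.
\end{lemma}

The mutual information of the pair is only $\gamma$. The lemma says that a variable carrying far more than $\gamma$ bits may still fail to remove it.

\begin{proof}
We may assume $\gamma\ge1$. Expand the indicator of $E(S,\gamma)$ in the characters $\chi$ of $\F_2^\gamma$. For $\chi\ne1$, the matrix $(\chi(\vartheta(yy')))_{y,y'}$ is a Hadamard matrix. So $(\chi(z+z'+\vartheta(yy')))$, as a matrix indexed by $S$, has norm $(2^\gamma N)^{1/2}$. For sub-probability vectors $\phi,\phi'$ on $S$ with entries at most $N^{-3/4}$, it follows that
\begin{equation}\label{eq:mix}
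(\phi\otimes\phi')(E(S,\gamma))\le2^{-\gamma}+(2^\gamma N)^{1/2}N^{-3/4}\le2^{1-\gamma}.
\end{equation}
Call a value of $s^\pm$ {\em light} for $w$ if its probability given $G$ and $W=w$ is at most $N^{-3/4}$. For each $w$ at most $N^{3/4}$ values are not light, and every value has probability at most $2/N$ given $G$. So both $s^-$ and $s^+$ are light for $W$ with probability at least $1-4N^{-1/8}\ge1/2$ given $G$.

Let $p_w$ be the probability of this event given $G$ and $W=w$. By (\ref{eq:mix}), the product of the conditional marginals gives mass at most $2^{1-\gamma}$ to the pairs of light values in $E(S,\gamma)$. The data processing inequality yields $I(s^-;s^+|W=w,G)\ge p_w(\gamma-1)-1$. Now average over $w$.
\end{proof}

\begin{lemma}\label{l:baire}
Suppose that (i) fails. The automorphisms that have an $n$-tower for infinitely many $n$ form a dense $G_\delta$ set.
\end{lemma}
\begin{proof}
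Having an $n$-tower is an open condition. Indeed, let $T$ have one, and let $T'\to T$. Remove from $B$ the points that return to $B$ under $T'$ in fewer than $L_k$ steps, and remove some further points to make $s$ uniform again. The measure removed tends to $0$. So does the measure of the set where the $P$-names of length $L_k$ under $T$ and $T'$ differ. The strict inequalities in (a) and (c) therefore persist.

It remains to find in any non-empty open set an automorphism with an $n$-tower for some arbitrarily large $n$. There are $N=2^q\ge2$, $\epsilon>0$, and a cyclic ordering $(I_i)_{i\in\mathbb Z/N}$ of the dyadic intervals of length $1/N$, such that the open set contains every $T'$ that maps each $I_i$ into $I_{i+1}$ off a set of total measure $\epsilon$. The function $P$ equals $1$ on half of the $I_i$. Averaging over $c$, we find a $c$ such that $P(I_i)\ne P(I_{i+c})$ for at least $N/2$ indices $i$.

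Let $n>1/\epsilon$ be a multiple of $N$. Attach the itinerary $(I_i)_{0\le i<n}$ to the bit $0$ and the itinerary $(I_{i+c})_{0\le i<n}$ to the bit $1$, and let $u_0,u_1$ be their $P$-names. Each $s\in S_k$ then gives an itinerary of length $L_k$ that visits all the $I_i$ equally often. Cut $[0,1)$ into $L_k|S_k|$ equal intervals. Index them by pairs $(s,i)\in S_k\times\mathbb Z/L_k$, so that $(s,i)$ lies in the $i$th interval of the itinerary of $s$. The map that translates $(s,i)$ onto $(s,i+1)$ has an $n$-tower. It follows the cyclic order off a set of measure $1/n$.
\end{proof}

\begin{lemma}\label{l:iet}
Every ergodic automorphism $T$ of finite entropy is isomorphic to a countable interval exchange with $\lambda(r<e^{-t})=O(1/t)$.
\end{lemma}
\begin{proof}
Put $B_0:=[0,1)$. By exhaustion, choose $B_j\subset B_{j-1}$ maximal modulo null sets among the subsets whose return times are at least $2^j$. Every visit to $B_{j-1}$ is less than $2^j$ steps away from a visit to $B_j$. So the longest return time grows by at most $2^{j+1}$ at stage $j$, and the return times to $B_j$ lie in $[2^j,2^{j+2}]$.

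Fix a finite generator. Split the tower over $B_j$ into columns according to the height, the name in the generator, and the times of the visits to $B_1,\dots,B_j$. Let $\mathcal Q_j$ be the partition into the levels of these columns. The partitions $\mathcal Q_j$ increase and generate, and the top levels have total measure at most $2^{-j}$. A column of height $\ell$ has at most $\ell+j$ visits to $B_1,\dots,B_j$ in all, which can be arranged in at most $2^{2\ell+j}$ ways. Hence $|\mathcal Q_j|\le\exp(c2^j)$ for some constant $c$.

Assign to the atoms of the $\mathcal Q_j$ nested intervals whose lengths are their measures. When subdividing the levels of a column, list the pieces in the same order on every level. This defines an isomorphism under which $T$ is a translation on each level of $\mathcal Q_j$ that is not a top level. For each point, take as its interval the first such level containing it. Then $\lambda(r<e^{-t})\le2^{-j}+2\exp(c2^j-t)$ for every $j$. For large $t$, choose $j$ with $t/4<c2^j\le t/2$.
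\end{proof}

\smallskip
\noindent{\em Proof of Theorem~\ref{th:main}.}
For {\em (i) $\Rightarrow$ (ii)}, take the model of Lemma~\ref{l:iet}. It has $\lambda(g>t)=O(1/t)$, and (i) gives $\sum_i2^{-i}\Phi(2^{i+1})<\infty$, so $\Phi(g)$ is integrable. The implication {\em (ii) $\Rightarrow$ (iii)} holds because a generic automorphism is ergodic with zero entropy.

Now suppose that (i) fails. By Lemma~\ref{l:baire}, it suffices to show that a factor $T$ of a model of class $\Phi$ has no $n$-tower for large $n$. Assume that it has one. From now on constants may depend on the model and on $\Phi$, but not on $n$ or $j$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $j$.

{\em Blocks.} Draw a point from $\mu$ conditioned on $\pi^{-1}B$. Cut the first $L_k$ steps of its orbit into pieces of length $L_j$, and choose one uniformly at random. We call it a {\em $j$-block}. It has a starting point $x\in\Omega$ and a label in $S_j$, namely the corresponding part of $s$. The label is uniform, since the graphs have uniform marginals. A uniformly chosen one of the $2m$ sub-blocks of a $(j+1)$-block is distributed as a $j$-block.

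The $i$th iterate of the original point has the law of $\mu$ conditioned on $\pi^{-1}T^iB$. So by (a), for a $j$-block,
\begin{equation}\label{eq:law}
\sum_{i<L_j}\operatorname{law}(f^ix)\le2L_j\mu,\qquad\sum_{i\le L_j}\operatorname{law}(f^ix)\le4L_j\mu .
\end{equation}

Put $r_j:=2^{-C_1t_j}$, where $C_1$ is a large integer depending only on $d,\alpha,p$. The {\em observation} of a $j$-block is the sequence of cubes of side $r_j$ that contain $f^ix$, $0\le i\le L_j$. Let $\tau_j$ be the conditional entropy of the label of a $j$-block given its observation. We show that $\tau_0$ is small and that $\tau_j/L_j$ must decrease by more than it can.

Fix a small $\epsilon>0$. Choose compact sets on which $P\circ\pi$ equals $0$ and $1$ respectively, of total measure greater than $1-\epsilon$. For large $n$ no cube of side $r_0$ meets both. By (c) and (\ref{eq:law}), the observation of a $0$-block then gives a guess of the word spelled by its label, wrong in an expected fraction of at most $2\epsilon+1/n$ of the places. Decode each piece of length $n$ to the nearer of $u_0,u_1$. A wrong bit needs at least $n/4$ wrong places, so the mean error probability of the $n^3$ bits is at most $8\epsilon+4/n$. As $\epsilon$ is arbitrary, Fano's inequality gives
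\begin{equation}\label{eq:start}
\tau_0/L_0=o(1)/n .
\end{equation}

Fix $j<k$, consider a $(j+1)$-block, and write $\ell=L_j$, $L=L_{j+1}$, $t=t_{j+1}$. Let $s^-,s^+\in S_j^m$ be the halves of its label, and let $O$ be its observation. Let $O^-$ and $O^+$ list the observations of its first and last $m$ sub-blocks. The grids are nested, so $O$ determines $O^\pm$. Conditioning on the index of a sub-block can only reduce entropy, so
\begin{equation}\label{eq:sub}
\tau_{j+1}\le H(s^-|O^-)+H(s^+|O^+)\le2m\tau_j .
\end{equation}

{\em The good event.} Let $G$ be the event that the starting point $x$ of this block satisfies
\begin{itemize}
\item[(G1)] $g(f^ix)\le t$ for $0\le i\le L$;
\item[(G2)] the sum of $b$ along each sub-block is at most $t$;
\item[(G3)] $\sum_{i<2m}a(A_\ell(f^{i\ell}x))-a(A_L(x))\le t$;
\item[(G4)] $\rho(x)\le L^{2/(p-1)}$;
\item[(G5)] no $f^ix$, $0\le i\le L$, is within $e^{2t}r_{j+1}$ of the boundary of a cube of side $r_j$.
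\end{itemize}

By (\ref{eq:law}), (G1) fails with probability at most $4L\mu(g>t)$, and (G4) with probability at most $2\|\rho\|_p^p/L=o(1)$. By (\ref{eq:law}) and H\"older's inequality, (G5) fails with probability at most
$$
4L\|\rho\|_p\big(4de^{2t}r_{j+1}/r_j\big)^{1-1/p}.
$$
This is $o(1)$ for large $C_1$, since $r_{j+1}/r_j\le2^{-C_1t/2}$ and $L\le e^t$.

Let $\bar a_j$ be the expectation of $a(A_{L_j}(x))/L_j$ for a $j$-block. By (\ref{eq:a}) and (\ref{eq:law}), $0\le\bar a_j\le C$. The left-hand side of (G3) is non-negative, with mean $L(\bar a_j-\bar a_{j+1})$. So (G3) fails with probability at most $n^2(\bar a_j-\bar a_{j+1})$.

For (G2), let $\psi(y):=\max(y-n,0)$, and let $\bar b_j$ be the expectation of $\psi$ at the average of $b$ along a $j$-block. Then $0\le\bar b_j\le C$. By convexity, the mean of $\psi$ over the $2m$ sub-block averages exceeds its value at the block average by a non-negative amount, whose expectation is $\bar b_j-\bar b_{j+1}$. If (G2) fails, some sub-block average exceeds $t/\ell=2n$. Then either the block average exceeds $n$, which has probability $o(1)$, or this amount is at least $n/(2m)$.

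Altogether, $\P(G^c)\le o(1)+\epsilon_j$, where
$$
\epsilon_j:=4L_{j+1}\mu(g>t_{j+1})+n^2(\bar a_j-\bar a_{j+1})+2n^2(\bar b_j-\bar b_{j+1}).
$$
By the definition of $\kappa_j$, and by telescoping,
$$
\sum_{j<k}\kappa_j\epsilon_j\le4\sum_{j<k}\big(\Phi(t_{j+1})-\Phi(t_j)\big)\mu(g>t_{j+1})+Cn^2\le4\int\Phi(g)\,d\mu+Cn^2 .
$$
Call $j$ {\em good} if $\epsilon_j\le1/4$. For large $n$, a good $j$ has $\P(G)\ge1/2$. Since $\kappa\ge n^3$,
\begin{equation}\label{eq:good}
\sum_{j\text{ good}}\kappa_j=(1-o(1))\,\kappa .
\end{equation}

{\em The gain at a good level.} Let $j$ be good, and let $F$ be the map of Lemma~\ref{l:ext} for $\ell$ and $t$. On $G$ all the sub-blocks start in $\Omega'$. Hence $F^ix=f^{i\ell}x$ for $i\le2m$, and (G3) says that $D(x)\le t$. Given $G$, the point $x$ has density at most $4L^{1+2/(p-1)}$, by (\ref{eq:law}) and (G4).

For large $C_1$ and $n$, Lemma~\ref{l:common} applies to this conditional law, with $\Lambda=e^{Ct}$ and $r=r_{j+1}$. It gives $Z^\pm$ and $W$, which on $G$ are functions of $O$. By the last statement of Lemma~\ref{l:ext} and (G5), on $G$ the variable $O^-$ is a function of $Z^-$, and $O^+$ is a function of $Z^+$. Therefore
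\begin{equation}\label{eq:upper}
I(O^-;O^+|W,G)\le C(m\log m+\log L).
\end{equation}
The binary logarithm of the number of values of $W$ is at most $(d+1)C_1L/n^2$. By (\ref{eq:h}), this is at most $mh_j/8$ for large $n$. So Lemma~\ref{l:graph} gives
\begin{equation}\label{eq:lower}
I(s^-;s^+|W,G)\ge\gamma_j/2-2 .
\end{equation}

Revealing whether $G$ occurs costs at most one bit. Hence
$$
\tau_{j+1}\le1+\P(G)\,H(s^-,s^+|O^-,O^+,W,G)+\P(G^c)\,H(s^-,s^+|O^-,O^+,G^c).
$$
Apply (\ref{eq:info}) to the first entropy, for each value of $W$, and subadditivity to the second. Then drop the conditioning on $W$ and on $G$ in the entropies of $s^-$ and of $s^+$. This gives
$$
\tau_{j+1}\le1+H(s^-|O^-)+H(s^+|O^+)-\P(G)\big(I(s^-;s^+|W,G)-I(O^-;O^+|W,G)\big).
$$
With (\ref{eq:sub}), (\ref{eq:upper}) and (\ref{eq:lower}) we obtain
\begin{equation}\label{eq:gain}
\tau_{j+1}\le2m\tau_j-\gamma_j/4+C(m\log m+\log L_{j+1}).
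\end{equation}

{\em Conclusion.} Use (\ref{eq:gain}) for the good $j$ and (\ref{eq:sub}) for the others, divide by $L_{j+1}=2mL_j$, and sum. The error terms, including the rounding in $\gamma_j$, add up to $O(n^{-4}\log n)$. By (\ref{eq:start}) and (\ref{eq:good}),
$$
0\le\frac{\tau_k}{L_k}\le\frac{o(1)}n-\frac{1-o(1)}{128n}+O\Big(\frac{\log n}{n^4}\Big).
$$
This is impossible for large $n$. So the last statement of the theorem holds, and with it {\em (iii) $\Rightarrow$ (i)}.
\qed

\smallskip
\noindent{\em Proof of Theorem~\ref{th:tail}.}
The first statement is Lemma~\ref{l:iet}. For the second, choose $1\le\theta_1<\theta_2<\dots$ tending to infinity with $\epsilon(\theta_i)\le2^{-i}$, and put $\Phi(t):=\sum_{i:\,\theta_i<t}\theta_i$. Each term contributes $1$ to $\int_1^\infty\Phi(t)t^{-2}\,dt$, so this integral diverges. A model with $\mu(g>t)=O(\epsilon(t)/t)$ has
$$
\int\Phi(g)\,d\mu=\sum_i\theta_i\,\mu(g>\theta_i)<\infty,
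$$
so it is of class $\Phi$. Theorem~\ref{th:main} now applies.
\qed

\end{document}
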